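# Modular heights and arithmetic theta series of orthogonal Shimura varieties over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the modular height of orthogonal Shimura varieties of signature (n,2), (n+2,0), …, (n+2,0), in every dimension and over every totally real field F ≠ ℚ. The formula is exact when F has odd discriminant and the lattice has odd squarefree discriminant. In general it holds up to rational multiples of the logarithms of an explicit finite set of primes. We also prove that the generating series of arithmetic special divisors is modular, and that its arithmetic degree is given by the derivative of an Eisenstein series.

## 1. Introduction

### Previous results

Over ℚ, modular heights were computed by Bost and Kühn for the modular curve, by Kudla–Rapoport–Yang [KRY] for Shimura curves, and by Bruinier–Burgos Gil–Kühn [BBK] for Hilbert modular surfaces. Hörmann [Hö] treated all signatures (n,2), up to logarithms of bad primes. Howard–Madapusi Pera [HM] proved modularity of arithmetic special divisors. The higher-dimensional results rest on Borcherds products and their expansions at cusps. For F ≠ ℚ there are no cusps.

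Over totally real fields, Yuan–Zhang [YZ] computed heights of CM points and Yuan [Y] computed heights of Shimura curves. Yuan proposed the higher-dimensional unitary and orthogonal cases [Y, §1.2]. In the unitary case, under local hypotheses, Guo [G2, G3] found the height formula and Qiu [Q] proved arithmetic modularity.

For orthogonal groups over F ≠ ℚ, the known results include modularity on the generic fibre [YZZ1, Br], archimedean identities [BY, GS], and X. Li's semi-global formula for zero-cycles at good odd primes [Li]. To my knowledge, the height formula in dimension at least two was open apart from products of curves, even modulo logarithms of rational numbers. So was Kudla's modularity problem [K3, Problem 4] for arithmetic divisors.

### New results

Let F have degree d ≥ 2 and discriminant $d_F$. Let $(\mathbb V,Q)$ be a totally positive incoherent quadratic space over $\mathbb A_F$ of dimension $m=n+2\ge3$. Thus for each real place σ there is a space $V(\sigma)$ over F that has signature (n,2) at σ and agrees with $\mathbb V$ elsewhere. It is anisotropic, since d ≥ 2. Put $k=m/2$ and $(x,y)=Q(x+y)-Q(x)-Q(y)$.

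The Shimura variety $X=X_K$ is smooth and projective over F, with
$$X_\sigma(\mathbb C)=SO(V(\sigma))\backslash D\times SO(\mathbb V_f)/K,\qquad D=\{[z]:(z,z)=0,\ (z,\bar z)<0\}.$$
Its tautological line bundle L carries the metric $\|z\|^2=-(z,\bar z)/(4\pi e^{\gamma})$, where γ is Euler's constant.

Let $\Lambda\subset\mathbb V_f$ be an $\widehat{\mathcal O}_F$-lattice on which Q is integral. Its *discriminant* $\mathfrak D$ is the ideal generated by the Gram determinant, halved in odd rank. Call a rational prime p

- *good* if it is prime to $\mathfrak D$, and either p > 2 or $d_F$ is odd;
- *admissible* if it is good, or if it is odd and $v(\mathfrak D)\le1$ for all $v\mid p$.

In §2 we extend L to a hermitian ℚ-line bundle $\bar L$ on an integral model. For an effective cycle Y of dimension r, put
$$\deg Y=L^r\cdot Y,\qquad h(Y)=\bar L^{r+1}\cdot\overline Y/\deg Y.$$
Write $N_v$ for the size of the residue field at v, and set
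$$c_0=\frac d2\log(4\pi e^\gamma),\qquad \mathsf L(r,\chi)=\frac{L'(1-r,\chi)}{L(1-r,\chi)}+\frac d2\sum_{j=1}^{r-1}\frac1j .$$
Here $L(s,\chi)$ is the finite Hecke L-function of F, so $L(s,1)=\zeta_F(s)$.

**Theorem A.** *Modulo rational multiples of log p for the non-admissible primes p,*
$$h(X)=(n+1)c_0-2\sum_{i=1}^{\lfloor (n+1)/2\rfloor}\mathsf L(2i,1)+
\begin{cases}-\mathsf L(k,\chi)-\frac12\log \mathrm N\mathfrak D,& n\text{ even},\\[4pt]
\displaystyle\frac12\sum_{v\mid\mathfrak D}\frac{N_v^{(n+1)/2}-\varepsilon_v}{N_v^{(n+1)/2}+\varepsilon_v}\log N_v,& n\text{ odd}.\end{cases}$$
*Here χ is the character of $F(\sqrt{(-1)^k\det\mathbb V})$. The last sum runs over places above admissible primes, and $\varepsilon_v=\pm1$ according as the unimodular part of $\Lambda_v$ is split or not.*

*In particular, the formula is exact if $d_F$ is odd and $\mathfrak D$ is odd and squarefree.*

The shape of this formula agrees with the conjectures of Maillot–Rössler [MR].

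For the second theorem, let φ be a ℚ-valued function on $\Lambda^\vee/\Lambda$. It determines special divisors $Z_t$, Kudla's Green functions $\Xi_t(y)$, and an incoherent Eisenstein series $E(\tau,s)$, recalled in §§2 and 4. Here $\tau\in\mathbb H^d$, $y=\operatorname{Im}\tau$ and $q^t=e^{2\pi i\operatorname{tr}(t\tau)}$.

**Theorem B.** *There are a normal projective model of X over $\mathcal O_F$ and ℚ-Cartier divisors $\mathcal Z_t$ extending the $Z_t$, given at every good prime by Zariski closure in the smooth model, such that*
$$\widehat\Theta(\tau)=-\varphi(0)\bar L+(0,\Xi_0(y))+\sum_{t\ne0}(\mathcal Z_t,\Xi_t(y))\,q^t$$
*is a nonholomorphic Hilbert modular form of weight k with values in $\widehat{\mathrm{Pic}}_{\mathbb C}$. Moreover,*
$$\widehat\Theta(\tau)\cdot\bar L^n/\deg X=-E'(\tau,0)-h(X)E(\tau,0).$$

Here $\widehat{\mathrm{Pic}}_{\mathbb C}$ consists of arithmetic divisors with complex coefficients, modulo the span of the principal ones. As in [KRY], modularity means that $\widehat\Theta$ is a finite sum of fixed classes times scalar modular functions, plus a smooth function on $\mathbb H^d\times X(\mathbb C)$ that is modular in τ.

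If all primes are good, the divisors in Theorem B involve no choices. At the remaining primes we prove that suitable vertical components exist, but we do not identify them.

### Method

We adapt two ideas from Guo [G2].

1. Pair the generating series with a cycle of degree zero, so that modularity on the generic fibre suffices. This device also appears in [Q, MZ].
2. Choose auxiliary Shimura subvarieties by weak approximation, one prime at a time. Then remove the errors using the linear independence of the numbers log p.

Guo compares the ambient variety with a CM cycle, which requires computing supersingular intersection multiplicities. We compare it with a *special divisor*, inducting on the dimension as in [Hö]. A monodromy argument shows that no vertical components occur, so no such multiplicities are needed. The error in the desired formula then becomes a cusp form whose coefficients grow like those of an Eisenstein series, and so it vanishes.

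## 2. Standard facts and the Hodge bundle

We take $K=\prod K_v\subset SO(\Lambda)$, acting trivially on $\Lambda^\vee/\Lambda$, with $K^p$ neat for every p. Write $F_+$ for the totally positive elements of F.

A *subspace* $\mathbb V^\flat\subset\mathbb V$ always means the orthogonal complement of a totally positive space P over F. It gives a finite map $j:X^\flat\to X$ with $j^*L=L^\flat$. By weak approximation in $V(\sigma)$, a basis of P can be chosen in prescribed open sets at finitely many finite places.

For $x\in\mathbb V_f$ with $Q(x)\in F_+$, let $Z(x)$ be the push-forward of the Shimura variety of $x^\perp$. For a K-invariant Schwartz function φ and $t\in F_+$, put
$$Z_t=\sum_{x\in K\backslash\{Q=t\}}\varphi(x)Z(x).$$
Its pull-back to $D\times\{g\}$ is $\sum_{Q(x)=t}\varphi(g^{-1}x)\operatorname{div}(x,\cdot)$, with x running over $V(\sigma)$. Put $Z_t=0$ for other $t\neq0$, and $[Z_0]=-\varphi(0)L$.

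We use four groups of known results.

**(F1) Canonical models** [Mi, Chapters II–III; YZZ1]. The bundle L is an isotropic line in a quadratic bundle, and $T_X=\mathrm{Hom}(L,L^\perp/L)$. These objects, the Hecke action and the maps j are defined over F and functorial in $\mathbb V$. They have their usual analytic description at every σ. The F-scheme X is connected, and $\mathrm{Spin}(\mathbb V_f)$ acts trivially on the geometric components of the tower.

**(F2) Good reduction.** Let p be good and $K_p=SO(\Lambda_p)$. At each $v\mid p$, the tower over $K^p$ has smooth projective models $\mathcal X$, with finite étale transition maps and an action of $SO(\mathbb V_f^p)$. The models are functorial for morphisms of Shimura data that extend to the group schemes $SO(\Lambda_p)$. At almost all p they come from one global model.

For existence, see [Ki, KMP] when $p\nmid d_F$, and [KPZ, Li] when p > 2. For functoriality, projectivity and gluing, see [DY], [Wu] and [Lo] respectively. Our hypothesis at 2 is used only here.

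If p is also good for $\Lambda^\flat=\Lambda\cap\mathbb V^\flat_f$, then j extends to the models. Indeed, the discriminant module of $\Lambda^\flat_v$ is 0 or $\mathcal O_v/2$. The semisimple group scheme $SO(\Lambda^\flat_v)$ acts trivially on it, and hence maps to $SO(\Lambda_v)$.

**(F3) Generating series** [KM, K1, K2, YZZ1]. On $X_\sigma(\mathbb C)$ put $R(x,z)=|(x,z)|^2/|(z,\bar z)|$ and
$$\Xi_t(y)=\sum_{Q(x)=t}\varphi(g^{-1}x)\int_{y_\sigma}^\infty e^{-4\pi uR(x,z)}\frac{du}u\quad(t\neq0),\qquad \Xi_0(y)=-\varphi(0)\log y_\sigma .$$
For t ≠ 0 this is a Green function for $Z_t$, with singularity $-\log|f|^2$. Let $\omega_t(y)$ be its curvature, and put $\omega_0=-\varphi(0)c_1(\bar L)$. The series
$$Z(\tau)=\sum[Z_t]q^t,\qquad\Theta(\tau)=\sum\omega_t(y)q^t$$
are modular of weight k, with values in $\mathrm{Pic}(X)_{\mathbb C}$ and in smooth forms respectively. They transform under $SL_2(F)$ through the Weil representation on φ. Also $\deg Z(\tau)=-E(\tau,0)\deg X$.

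**(F4) Curves** [Y, Theorem 1.1; YZ, Theorem 1.7]. Let C be a quaternionic Shimura curve of maximal level. Equip its canonical bundle with the canonical integral structure and the metric $\|d\tau\|=2\operatorname{Im}\tau/\sqrt{4\pi e^\gamma}$. Let P be a CM point for the maximal order of a CM extension F′/F with character η. Assume that no finite place ramifies in both F′ and the quaternion algebra. Then, modulo $\mathbb Q\log N_v$ for the finite places v ramified in the algebra,
$$h(C)=2c_0-2\mathsf L(2,1),\qquad h(P)=h_{F'}:=c_0-\mathsf L(1,\eta)-\tfrac12\log \mathrm N\mathfrak f_\eta,$$
where $\mathfrak f_\eta$ is the conductor. Yuan's normalization of $h(C)$ has an extra factor 2 in the denominator.

### Definition of $\bar L$

The Gram determinant of $L^\perp/L$, halved if n is odd, gives an isomorphism $\omega_X^{2}\cong L^{2n}$.

- At a good prime, let $\mathcal L$ be the ℚ-line bundle on the smooth model for which this extends to $\omega_{\mathcal X}^2\cong\mathcal L^{2n}$.
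- At another admissible prime p, choose $\mathbb V^+=\mathbb V\oplus\mathbb A_Fe$ and a lattice $\Lambda^+$ for which p is good. We require $e\in\Lambda_v^+$, $\Lambda_v=\Lambda_v^+\cap e^\perp$ and $v(Q(e))=v(\mathfrak D)$ for all $v\mid p$. This is possible because $\langle c\rangle$ and $\langle-c\rangle$ are orthogonal complements in a hyperbolic plane. Use the pull-back of $\mathcal L^+$. The proof of Theorem A shows that the height is independent of this choice.
- At the finitely many non-admissible primes, use any model.

Pulling back to level K gives $\bar L$ on a normal projective model of X. By the projection formula, h(X) does not change when K shrinks. Changing the model at a prime ℓ changes heights by elements of $\mathbb Q\log\ell$.

**Convention for §§3–6.** Fix a good prime p. Take $K_p=SO(\Lambda_p)$, and allow arbitrary models at other primes. Write ≡ for congruence modulo
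$$\mathcal R_p=\sum_{\ell\ne p}\mathbb Q\log\ell .$$
The prime-to-p Hecke action preserves $\bar L$ at p and at infinity. Witt's theorem therefore gives:

**(H)** Modulo $\mathcal R_p$, the height $h(Z(x))$ depends only on Q(x) and the $K_p$-orbit of $x_p$.

## 3. Two lemmas on good reduction

**Lemma 1.** *Let $\mathbb V^\flat\subset\mathbb V$ have dimension at least 3, and suppose p is good for $\Lambda^\flat$. Then $j^*\mathcal L=\mathcal L^\flat$ above p.*

*Proof.* The difference is a vertical ℚ-divisor. Since $X^\flat$ is connected and its models are smooth and projective, it suffices to find one point $z\in X^\flat(\bar F)$ where the two integral structures agree over every valuation ring $\mathfrak o\subset\bar F$ above p.

Choose a plane $\mathbb W\subset\mathbb V^\flat$ with $\Lambda_p\cap\mathbb W_p$ unimodular, and take z in the tower of $\mathbb W$. Put $\mathcal O=\mathcal O_F\otimes\mathbb Z_{(p)}$. Let M range over nonzero totally positive quadratic $\mathcal O$-lattices of unit discriminant. Let $X_M$ be the Shimura variety of $\mathbb W\oplus M_{\mathbb A}$, with lattice $(\Lambda_p\cap\mathbb W_p)\oplus M_p$ at p. Both $X^\flat$ and X have this form.

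A basis ζ of $L_z$ identifies $T_zX_M$ with $M_{\bar F}$. The tangent space of the smooth model along z is then an $\mathfrak o$-lattice $\mathcal T(M)\subset M_{\bar F}$. We claim that ζ can be chosen so that
$$\mathcal T(M)=M_{\mathfrak o}\quad\text{for every }M.$$
Then ζ generates $\mathcal L_z$ for every M, which proves the lemma.

By (F2), a primitive isometric embedding $M\to M'$ sends $\mathcal T(M)$ into $\mathcal T(M')$. This applies in particular to automorphisms. Put $\Pi=E_8\otimes\mathcal O$. We first show
$$\mathcal T(M)=\mathcal T(M\oplus\Pi)\cap M_{\bar F}.\tag{1}$$

Choose $\rho\in SO(E_8)$ of order 2 or 3, prime to p, with no nonzero fixed vector. Choose prime-to-p levels so that $X_M\to X_{M\oplus\Pi}$ is a closed immersion [Ki, Lemma 2.1.2]. After intersecting conjugates, we may assume that ρ normalizes the level.

The fixed scheme $\mathcal Y$ of ρ on $\mathcal X_{M\oplus\Pi}$ is smooth, because the action is tame [Ed, Proposition 3.4]. Since ρ fixes no nonzero normal vector, $X_M$ is a union of components of its generic fibre. Thus $\mathcal X_M$ maps properly and birationally onto the corresponding components of $\mathcal Y$. Over the strict henselization, all connected components of source and target have irreducible special fibres. So no divisor is contracted, and the map is an isomorphism by purity of the exceptional locus. This proves (1).

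The root reflections generate the ring $\mathrm{End}(E_8)$. Indeed, products of the operators $(\alpha_i,\cdot)\alpha_i$ along paths in the Dynkin diagram give all $\pm(\alpha_j,\cdot)\alpha_i$. Hence $\mathcal T(\Pi)$ is a scalar multiple of $\Pi_{\mathfrak o}$. Rescale ζ to make them equal. The projections of $\Pi^r$ onto its factors also lie in the ring generated by reflections, so (1) gives $\mathcal T(\Pi^r)=\Pi^r_{\mathfrak o}$.

Every M embeds primitively in $\Pi^r$ for large r. Locally this holds because $\Pi^r_v$ is hyperbolic. Globally it follows from Hasse–Minkowski, Witt's theorem and weak approximation. Therefore $\mathcal T(M)\subset M_{\mathfrak o}$.

Conversely, let $x\in M$. Choose $u,u'\in\Pi$ such that $Q(x+u)$ and $(u,u')$ are units of $\mathcal O$. Both u and u′ lie in $\mathcal T(M\oplus\Pi)$. Reflecting u′ in x+u shows that x+u lies there too. By (1), $x\in\mathcal T(M)$. ∎

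**Lemma 2.** *In Lemma 1, suppose $\mathbb V^\flat=e^\perp$. If $t\in F_+$ and $t/Q(e)$ is not a square, then $j^*\overline{Z_t}$ has no vertical component above p.*

*Proof.* Choose a finite place $w\nmid p$ where $t/Q(e)$ is not a square. Shrink $K_w$ through normal open subgroups with trivial intersection, obtaining levels $K=K_0\supset K_1\supset\cdots$. Work over the strict henselization at a place above p.

Suppose a component $Y_0$ of the special fibre of $\mathcal X^\flat$ maps into the support of $\overline{Z_t}$. Choose compatible components $Y_i$ above $Y_0$, at the levels $K_i\cap SO(\mathbb V^\flat_f)$. Smoothness and projectivity identify special and generic components. So by (F1), every $Y_i$ is stable under the open subgroup
$$\Gamma=K_w\cap\operatorname{im}\mathrm{Spin}(\mathbb V^\flat_w)\subset SO(\mathbb V^\flat_w).$$
Put
$$C_i=\{x\in\operatorname{supp}\varphi:\ Q(x)=t,\ j(Y_i)\subset\overline{Z(x)_{K_i}}\}.$$
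These sets are nonempty, compact, decreasing and Γ-stable.

The number of $K_i$-orbits in $C_i$ is bounded independently of i. To see this, note that for vectors of equal norm, $Z(x)_{K_i}$ and $Z(x')_{K_i}$ share a component only if $x'\in\pm K_ix$. This follows from the complex uniformization. On the other hand, the level maps are étale. So the number of components of the pulled-back divisor through a point is bounded by the number of étale branches of $\bigcup_x\overline{Z(x)_K}$ at its image.

Consequently the projection of $\bigcap C_i$ to $\mathbb V_w$ is finite, nonempty and Γ-stable. Each of its elements is fixed by an open subgroup of $SO(\mathbb V_w^\flat)$, and so lies in $F_we$. This makes $t/Q(e)$ a square at w, a contradiction. ∎

## 4. The Eisenstein series

Let $\mathfrak d_v$ generate the local different. On row vectors put
$$\|(c,c')\|=\prod_\sigma(c_\sigma^2+c_\sigma'^2)^{1/2}\prod_v\max(|c/\mathfrak d_v|_v,|c'|_v).$$
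Let Φ be φ times the Gaussian, and let ω be the Weil representation for the standard additive character. Let $g_\tau$ be the usual upper triangular matrix taking i to τ, and B the Borel subgroup. Define
$$E(\tau,s)=\mathrm N(y)^{-k/2}\sum_{\beta\in B(F)\backslash SL_2(F)}\omega(\beta g_\tau)\Phi(0)\,\|(0,1)\beta g_\tau\|^{-s}=\sum_tE_t(y,s)q^t .$$

For factorizable φ, the usual unfolding gives
$$E_t(y,s)=1_{t=0}\,\varphi(0)\mathrm N(y)^{s/2}-A_t(s)\prod_\sigma W(t_\sigma,y_\sigma,s),\qquad A_t(s)=Cd_F^{-s}\prod_v\alpha_v(t,s).$$
The minus sign expresses incoherence, and C > 0 accounts for self-dual measures. With $\operatorname{vol}\Lambda_v=1$, the local factors are
$$\alpha_v(t,s)=(1-N_v^{-s})\sum_{j\ge0}N_v^{j(1-s)}\int_{v(Q(x)-t)\ge j}\varphi_v(x)\,dx,$$
$$W(t,y,s)=\frac{(2\pi)^{k+s}y^{s/2}}{\Gamma(k+\frac s2)\Gamma(\frac s2)}\int_{u>\max(0,-t)}e^{-4\pi yu}(u+t)^{k-1+s/2}u^{s/2-1}du .$$
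For t ≠ 0 and rational $\varphi_v$, the factor $\alpha_v$ lies in $\mathbb Q[N_v^{-s}]$. Adding a hyperbolic plane to the lattice shifts s by 1.

Suppose $v\nmid\mathfrak D$ and $\varphi_v=1_{\Lambda_v}$. Counting points on quadrics over the residue field gives, for even m,
$$\alpha_v=\begin{cases}1-\chi(v)N_v^{-k-s},&v(t)=0,\\ (1-\chi(v)N_v^{-k-s})(1+\chi(v)N_v^{1-k-s}),&v(t)=1.\end{cases}\tag{2}$$
For $m=2r+1$, v odd and $v(t)\in\{0,1\}$, it gives
$$\alpha_v=\frac{1-N_v^{-2r-2s}}{1-\chi_t(v)N_v^{-r-s}},\tag{3}$$
where $\chi_t$ is the discriminant character of the complement of a vector of norm t.

Formula (3) also holds for $v\mid2$ if $\varphi_v=1_{e+\Lambda_v}$, where $\Lambda_v=\Lambda_v^\flat\oplus\mathcal O_v\cdot2e$ and $t=Q(e)$. In that case one counts points on the smooth affine quadric $Q(x^\flat)+4t(u^2+u)=0$.

For $t\in F_+$ put
$$b_t(s)=A_t(s)\prod_\sigma\frac{(2\pi)^kt_\sigma^{k-1}(\pi t_\sigma)^{s/2}}{\Gamma(k+s/2)},\qquad b_t=b_t(0),\quad b_t'=b_t'(0).$$
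Set $b_0=-\varphi(0)$, and let all other $b_t,b'_t$ be zero. With $\psi=\Gamma'/\Gamma$, and for $t\in F_+$ with $b_t\ne0$,
$$\frac{b_t'}{b_t}=\frac d{ds}\Big|_{0}\log\prod_v\alpha_v(t,s)-\log d_F+\frac12\log \mathrm Nt+\frac d2(\log\pi-\psi(k)).\tag{4}$$
Modulo $\mathcal R_p$, the finitely many exceptional factors away from p may be replaced by the generic ones. We will also use the functional equation
$$\frac{L'}L(r,\chi)+\frac{L'}L(1-r,\chi)=d(\log2\pi-\psi(r))-\log(d_F\,\mathrm N\mathfrak f_\chi),\tag{5}$$
valid when $\chi^2=1$ and χ has parity $(-1)^r$ at all real places.

Write $\operatorname{av}_Xf=\frac1{2\deg X}\sum_\sigma\int_{X_\sigma}f\,c_1(\bar L)^n$. The next lemma is the divisor case of the archimedean arithmetic Siegel–Weil formula [GS]. We include a proof to fix the constants.

**Lemma 3.** *The series E is regular at s = 0. For all $t\in F$,*
$$E_t(y,0)=-b_t,\qquad -E_t'(y,0)=b_t'+\operatorname{av}_X\Xi_t(y).$$

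*Proof.* For t > 0, subtract $t^{k-1+s/2}$ from $(u+t)^{k-1+s/2}$ in the integral defining W. For t ≤ 0, expand directly. In both cases
$$W(t,y,s)=1_{t>0}\frac{(2\pi)^kt^{k-1}(\pi t)^{s/2}}{\Gamma(k+s/2)}+\frac s2J(t,y)+O(s^2),$$
$$J(t,y)=\frac{(2\pi)^k}{\Gamma(k)}\int_0^\infty e^{-4\pi yu}\big((u+t)_+^{k-1}-t_+^{k-1}\big)\frac{du}u .$$

Put $B_{t,\sigma}(s)=A_t(s)\prod_{\sigma'\ne\sigma}W(t_{\sigma'},y_{\sigma'},s)$. The Siegel–Weil formula for the anisotropic space $V(\sigma)$ [YZZ2, §2.1] says that $B_{t,\sigma}$ is regular at 0. It also says that, for $f(u)=e^{-cu}$ with c > 0, the mean over $X_\sigma$ of $\sum_{x\ne0,\,Q(x)=t}\varphi(g^{-1}x)f(R(x,z))$ is
$$B_{t,\sigma}(0)\frac{(2\pi)^k}{\Gamma(k-1)}\int_{u>\max(0,-t_\sigma)}f(u)(u+t_\sigma)^{k-2}du .$$
Here we use that, on a definite real space of dimension 2j, the self-dual measure pushes forward under |Q| to $(2\pi)^ju^{j-1}du/\Gamma(j)$.

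For t = 0 the sum is empty, so $B_{0,\sigma}(0)=0$, and the lemma follows. For t ≠ 0, integrate in c and then by parts. The mean of $\Xi_t(y)$ over $X_\sigma$ becomes $B_{t,\sigma}(0)J(t_\sigma,y_\sigma)$. The product rule now gives the result. If $t_\sigma<0$, only the place σ contributes on either side. ∎

By (F3), $\deg Z_t=b_t\deg X$. For $t\in F_+$ define
$$\delta(t,\varphi)=\frac{\bar L^n\cdot\overline{Z_t}}{\deg X}-b_t\,h(X)-b_t' .$$
Both theorems will follow from the next statement.

**Proposition 4.** *Let φ be a ℚ-valued Schwartz function that is supported on $\Lambda_p^\vee\times\mathbb V_f^p$ and invariant under translation by $\Lambda_p$. Then $\delta(t,\varphi)\equiv0$ for all $t\in F_+$.*

By linearity, and after shrinking $K^p$, we may assume that φ is a product of characteristic functions of lattice cosets, with cosets of $\Lambda_v$ for $v\mid p$.

Suppose first that $b_t=0$. Then $Z_t=0$, and $\alpha_v(t,0)=0$ for some v.

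- If $v\mid p$, then $\Lambda_v$ splits off a hyperbolic plane, so the values of Q on our coset fill one class modulo $\mathcal O_v$. This class misses t, and hence $\alpha_v(t,s)$ vanishes identically.
- If $v\nmid p$, then $b_t'\in\mathbb Q\log N_v$. Indeed, after removing a large enough finite set of factors $\alpha_w$ from $b_t(s)$, its value at 0 is rational. This follows from Siegel's mass formula for a totally definite space that has the same dimension and determinant and represents t.

So we may assume $b_t>0$. The claim is then
$$h(Z_t)-h(X)\equiv b_t'/b_t.\tag{6}$$

## 5. Proof of Proposition 4 for curves

Let n = 1. Then $\mathbb V$ is the trace-zero part of an incoherent quaternion algebra, with $Q=c\cdot\mathrm{Nrd}$. We can take $c\in F_+$ to be a unit at p, and $\Lambda_v=M_2(\mathcal O_v)^{\operatorname{tr}=0}$ for $v\mid p$.

At small prime-to-p level, the quaternionic curve is a Galois étale cover of X. This cover extends étale to the smooth models. Indeed, in genus at least two, smooth models are unique and automorphisms act faithfully on their reductions, so purity applies.

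For $z=\left(\begin{smallmatrix}\tau&-\tau^2\\1&-\tau\end{smallmatrix}\right)$ and $Q=\det$, we have $Q(\partial_\tau z)=-1$ and $-(z,\bar z)=4(\operatorname{Im}\tau)^2$. Hence $\bar L$ agrees at p and at infinity with the bundle in (F4), and
$$h(X)\equiv2c_0-2\mathsf L(2,1).\tag{7}$$

Let $F'=F(\sqrt{-t/c})$, with character η. For x of norm t and $v\mid p$, let $i_v(x)$ be the conductor exponent of the order $F_v[x_v]\cap M_2(\mathcal O_v)$. These exponents classify the $K_p$-orbits of $x_p$.

**Step 1: maximal orders.** Suppose all $i_v(x)=0$. We claim that $h(Z(x))\equiv h_{F'}$, without the ramification hypothesis of (F4).

Put $\mathbb W=x^\perp\subset\mathbb V$ and $\mathbb V^+=\mathbb V\oplus(E_8)_{\mathbb A}$, with the direct sum lattice. Choose $x_1\in Fx\oplus(E_8)_F$ close to x at p, such that $\mathbb V_1=\mathbb W\oplus\mathbb A_Fx_1$ is isotropic at every finite place ramified in F′. This is possible because a space of dimension 9 represents every element of a p-adic field.

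Then p is good for $\mathbb V_1$, the exponents of $x_1$ are zero, and (F4) applies to its curve. The cycles $Z(x)$ and $Z(x_1)$ both come from $\mathbb W$, so they have the same support in $X^+$. The claim follows from Lemma 1 and (H).

**Step 2: all orders.** Fix $v\mid p$. Write $N=N_v$ and $\eta_v=\eta(v)\in\{0,\pm1\}$.

Let $\pi_1,\pi_2:\mathcal C_0\to\mathcal C$ be the Hecke correspondence at v on the quaternionic curve. By [Ca], it is étale at the other places above p. At v the scheme $\mathcal C_0$ is regular, and its fibre consists of two copies A, B of $\mathcal C_v$ crossing transversally. The degrees of $\pi_1$ on A and B are 1 and N. Those of $\pi_2$ are N and 1.

The divisor $\omega_{\mathcal C_0}-\pi_1^*\omega$ is supported on B, and adjunction on A shows that it equals B. By symmetry, $\pi_2^*\omega-\pi_1^*\omega=B-A$, which pushes forward under $\pi_1$ to $(N-1)\mathcal C_v$. So the N+1 Hecke neighbours P′ of any point P satisfy
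$$\sum_{P'}\big(h(P')-h(P)\big)\equiv(N-1)\log N.$$

A point of exponent 0 has $N-\eta_v$ neighbours of exponent 1, and its other neighbours have exponent 0. A point of exponent i > 0 has one neighbour of exponent i−1 and N of exponent i+1. Put $\mu_0=1$ and $\mu_i=N^{i-1}(N-\eta_v)$. Solving the recursion gives
$$h(Z(x))\equiv h_{F'}+\sum_{v\mid p}H_{i_v(x)}\log N_v,\qquad H_i=i-\frac{(1-\eta_v)(N^i-1)}{(N-1)\mu_i}.$$

The coset supporting $\varphi_v$ is $\{\xi-\nu/2:\xi\in M_2(\mathcal O_v),\ \operatorname{tr}\xi=\nu\}$ for some $\nu\in\mathcal O_v$. Its vectors of norm t correspond to the ξ with a fixed characteristic polynomial f, of discriminant −4t/c. Let $\kappa=\kappa_v$ be the conductor exponent of $\mathcal O_v[\xi]$, so that
$$v(4t)=2\kappa+v(\mathfrak f_\eta).\tag{8}$$

The orbits that occur have exponents $0\le i\le\kappa$. The degree of Z(x) is inversely proportional to the volume of the stabilizer of x in K. The relative weights of these orbits are therefore the unit indices $\mu_i$. Hence
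$$h(Z_t)\equiv h_{F'}+\sum_{v\mid p}\frac{\sum_{i\le\kappa}\mu_iH_i}{\sum_{i\le\kappa}\mu_i}\log N_v.\tag{9}$$

**Step 3: comparison with the density.** Put $T=N^{-1-s}$. The off-diagonal entries of ξ form a hyperbolic plane. So $\alpha_v=(1-T)\sum_jn_jT^j$, where $n_j$ counts the roots of f modulo $\varpi_v^j$.

For κ = 0 this equals $(1-T^2)/(1-\eta_vT)$. For κ > 0, write $f(u_0+\varpi_vu)=\varpi_v^2f_1(u)$, where $f_1$ has exponent κ−1. Then $n_0=n_1=1$ and $n_j(f)=Nn_{j-2}(f_1)$. Therefore
$$\alpha_v=\frac{1-T^2}{1-\eta_vT}\,T^\kappa U_\kappa(s),\qquad U_0=1,\quad U_\kappa=T^{-\kappa}-\eta_vT^{1-\kappa}+NT\,U_{\kappa-1}.$$
This gives $U_\kappa(0)=\sum_{i\le\kappa}\mu_i$ and
$$U'_\kappa(0)-U'_{\kappa-1}(0)=\Big(\kappa\mu_\kappa+\eta_vN^{\kappa-1}-\sum_{i<\kappa}\mu_i\Big)\log N=\mu_\kappa H_\kappa\log N.$$
So the v-term of (9) is $U_\kappa'(0)/U_\kappa(0)$.

By (3), (4), (8) and $\psi(3/2)=2-\gamma-2\log2$,
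$$\frac{b_t'}{b_t}\equiv\frac{L'}L(1,\eta)-2\frac{\zeta_F'}{\zeta_F}(2)-\log d_F+\frac12\log \mathrm N\mathfrak f_\eta+\frac d2(\log\pi+\gamma-2)+\sum_{v\mid p}\frac{U'_\kappa(0)}{U_\kappa(0)}.$$
By (5), the terms before the last sum add up to $h_{F'}-2c_0+2\mathsf L(2,1)$. Together with (7) and (9), this proves (6) for n = 1.

## 6. The induction

Let n ≥ 2, and assume Proposition 4 in dimension n−1. Fix $t_0\in F_+$ with $b_{t_0}>0$.

By weak approximation, choose a vector e with $a=Q(e)\in F_+$ such that $t_0/a$ is not a square and

**(∗)** $e\in\Lambda_p^\vee$, and a (for even m) or 4a (for odd m) is a unit at p.

The first condition can be imposed at an auxiliary place. For odd m, condition (∗) says that 2e spans an orthogonal summand of $\Lambda_p$. In both cases p is good for $\Lambda^\flat=\Lambda\cap e^\perp$.

For $\lambda\in Fe$, the function $\varphi_\lambda(x)=\varphi(x+\lambda)$ on $\mathbb V^\flat_f$ satisfies the hypothesis of Proposition 4. Put
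$$I(\tau,s)=\sum_{\lambda\in Fe}E^\flat(\tau,s,\varphi_\lambda)\,q^{Q(\lambda)}.$$
This is a finite sum of products of Eisenstein series and unary theta series.

Call a smooth function on $\mathbb H^d$ *decaying* if it has weight k for a congruence subgroup and tends to zero at every cusp.

**Step 1: E−I and E′−I′ are decaying at s = 0.** At each cusp, E and I have the same leading term. It comes from the section $\omega(g)\Phi(0)\|(0,1)g\|^{-s}$. The intertwining terms are $O(\mathrm N(y)^{-1/2+|s|/2})$, because both Eisenstein series have weight at least 3/2. All other terms decrease rapidly. These estimates are uniform for small s, so Cauchy's formula handles the derivative.

**Step 2: a functional of degree zero.** For an arithmetic divisor $\widehat D$, put
$$\langle\widehat D\rangle_X=\frac{\widehat D\cdot\bar L^n}{\deg X},\qquad\Delta(\widehat D)=\langle\widehat D\rangle_X-\langle j^*\widehat D\rangle_{X^\flat},$$
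using $j^*\bar L$ on $X^\flat$. Let $F_K=H^0(X,\mathcal O_X)$, which is a field by (F1). On a class pulled back from $\operatorname{Spec}\mathcal O_{F_K}$, both terms equal its arithmetic degree divided by $[F_K:F]$. So Δ kills these *base classes*.

In particular, Δ kills locally constant functions. By Hodge theory, there is a fixed current $\mathsf C$ with $\Delta(0,u)=\mathsf C(dd^cu)$ for all smooth u. Every vertical divisor above p is also a base class, since the model is smooth and projective there.

Choose a ℚ-linear lift $\mathbf s$ of $\mathrm{Pic}(X)_{\mathbb Q}$ to hermitian ℚ-line bundles, using the smooth model at p, with $\mathbf s(L)=\bar L$. For $t\in F_+$, represent $\mathbf s[Z_t]$ by an arithmetic divisor with generic fibre $Z_t$. Delete its vertical part above p and replace its Green function by $\Xi_t(y)$. Call the result $\widehat Z_t(y)$. For other t, put $\widehat Z_t(y)=\mathbf s[Z_t]+(0,\Xi_t(y))$.

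Then
$$G(\tau):=\sum_t\Delta\big(\widehat Z_t(y)-b_t\bar L\big)q^t=\Delta\mathbf s\big(Z(\tau)+E(\tau,0)L\big)+\mathsf C\big(\Theta(\tau)-c_1(\mathbf sZ(\tau))\big).$$
By (F3), the values of Z and Θ at any cusp are −L and $-c_1(\bar L)$ times the value of $E(\tau,0)$. Hence G is decaying.

**Step 3: a holomorphic cusp form.** With all Eisenstein series evaluated at s = 0, consider the decaying function
$$f=G+(E'-I')+h(X^\flat)(E-I)=\sum_tf_t(y)q^t.$$

For every t, including t = 0, we have the smooth function
$$\Xi_t(y)-\Xi_t(1)=-\sum_{Q(x)=t}\varphi(g^{-1}x)\int_1^{y_\sigma}e^{-4\pi uR(x,z)}\frac{du}u.$$
On $X^\flat$ we have $R(x^\flat+\lambda,z)=R(x^\flat,z)$. So this function restricts to the sum over λ of the corresponding functions for $(t-Q(\lambda),\varphi_\lambda)$. Termwise integration is justified because φ ≥ 0.

Lemma 3 for X and $X^\flat$ now shows that $f_t$ is independent of y. Thus f is holomorphic, and so it is a cusp form.

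Now let $t\in F_+$ with t/a not a square. No vector of norm t lies in Fe, so the complex uniformization gives
$$j^*Z_t=\sum_\lambda Z^\flat_{t-Q(\lambda)}(\varphi_\lambda),\qquad j^*\Xi_t=\sum_\lambda\Xi^\flat_{t-Q(\lambda)}(\varphi_\lambda).$$
By Lemma 2, the first identity extends to the Zariski closures above p. By Lemma 1, $j^*\bar L$ is the correct Hodge bundle of $X^\flat$ at p. Lemma 3 and the induction hypothesis therefore give
$$\langle j^*(\widehat Z_t-b_t\bar L)\rangle_{X^\flat}\equiv-I_t'+h(X^\flat)(E_t-I_t).$$
On X, Lemma 3 gives
$$\langle\widehat Z_t-b_t\bar L\rangle_X\equiv\delta(t,\varphi)-E_t'.$$
Subtracting, we obtain
$$f_t\equiv\delta(t,\varphi)\qquad(t\in F_+,\ t/a\notin F^{\times2}).\tag{10}$$

**Step 4: growth of coefficients.** Let r run over the rational primes congruent to 1 modulo a fixed, sufficiently divisible integer. Then $\alpha_v(t_0r^2,s)=\alpha_v(t_0,s)$ for $v\nmid r$.

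For $v\mid r$ we have $\alpha_v(t_0,0)\le2$. Counting nonzero isotropic vectors modulo v gives $\alpha_v(t_0r^2,0)\ge1/2$. Hence
$$b_{t_0r^2}\ge4^{-d}\,b_{t_0}\,r^{2d(k-1)}.\tag{11}$$

By (4), the class of $b_t'/b_t$ modulo $\mathcal R_p$ is the same for $t=t_0$ and $t=t_0r^2$. The same holds for $h(Z_t)$ by (H), since $Z(rx)=Z(x)$ and $\varphi_p(rx)=\varphi_p(x)$. Thus
$$\delta(t_0r^2,\varphi)/b_{t_0r^2}\equiv\delta(t_0,\varphi)/b_{t_0}.$$

Let $\theta:\mathbb C\to\mathbb Q$ be any ℚ-linear map that kills $\mathcal R_p$. Every cusp form of parallel integral or half-integral weight is a finite linear combination of cusp forms with rational coefficients [Sh, §§9–10]. So $\sum\theta(f_t)q^t$ is again a cusp form. The numbers $b_t$ are rational, so by (10) its coefficient at $t_0r^2$ is
$$b_{t_0r^2}\,\theta(\delta(t_0,\varphi))/b_{t_0}.$$

The coefficients of a cusp form of weight k ≥ 2 are $o(\mathrm Nt^{k-1})$. For k > 2 this follows from Hecke's bound. For k = 2 it follows from the Ramanujan bound [Bl]. Comparing with (11) gives $\theta(\delta(t_0,\varphi))=0$.

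Since θ was arbitrary, $\delta(t_0,\varphi)\in\mathcal R_p$. This proves Proposition 4. ∎

## 7. Proofs of the theorems

### Theorem A

Let p be good and n ≥ 2. Take a vector e with $t=Q(e)\in F_+$. Assume either that e satisfies (∗), or that p is odd, $e\in\Lambda_p$, and $v(t)\le1$ for all $v\mid p$. Choose a factorizable φ ≥ 0 with $\varphi_p=1_{e+\Lambda_p}$ and $\varphi(e)>0$.

For even m, formulas (2), (4), (5) and (6) give
$$h(Z_t)-h(X)\equiv\mathsf L(k,\chi)-c_0+\frac12\sum_{v\mid p,\ v(t)=1}\frac{N_v^{k-1}-\chi(v)}{N_v^{k-1}+\chi(v)}\log N_v.\tag{12}$$

For $m=2r+1$, we have $v(4t)=v(\mathfrak f_{\chi_t})$ at all $v\mid p$. Use (3) in place of (2), together with $\psi(r+\frac12)=2\psi(2r)-\psi(r)-2\log2$. This gives
$$h(Z_t)-h(X)\equiv2\mathsf L(2r,1)-\mathsf L(r,\chi_t)-c_0-\tfrac12\log \mathrm N\mathfrak f_{\chi_t}.\tag{13}$$

First take e satisfying (∗). Every x contributing to $Z_t$ also satisfies (∗). So each Z(x) comes from a space isomorphic to $e^\perp$, with a lattice for which p is good. By Lemma 1, its height is congruent to its own modular height. Starting from (7), equations (12) and (13) prove Theorem A modulo $\mathcal R_p$ by induction on n.

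Next let p be admissible but not good. Apply (12) or (13) to the pair $(\Lambda^+,e)$ used to define $\bar L$. The vectors of norm Q(e) in $\Lambda_p^+$ are primitive, and they form one $SO(\Lambda^+_p)$-orbit by Witt's theorem. Hence $h(Z_t^+)\equiv h(X)$ by (H).

The height $h(X^+)$ is already known modulo $\mathcal R_p$. If n is odd, then $\chi^+(v)=\varepsilon_v$ at the places $v\mid p$ dividing $\mathfrak D$. If n is even, then $\chi_t=\chi$, and its conductor agrees with $\mathfrak D$ above p. This gives Theorem A modulo $\mathcal R_p$ in both cases.

The difference between the two sides of Theorem A therefore lies in $\mathcal R_p$ for every admissible p. Logarithms of primes are linearly independent over ℚ. So the difference is a rational combination of logarithms of non-admissible primes. ∎

### Theorem B

Return to the level K of §2. The classes L and $[Z_t]$ span a finite-dimensional subspace of $\mathrm{Pic}(X)_{\mathbb Q}$. Choose a basis consisting of L and some of the $[Z_t]$. Lift it to a single model, using $\bar L$ for L and the prescribed closures at good primes. This defines a linear lift $\mathbf s$.

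For $t\in F_+$, represent $\mathbf s[Z_t]$ by a divisor with generic fibre $Z_t$. At a good prime p, the linear relation expressing $[Z_t]$ in our basis descends to level $SO(\Lambda_p)K^p$, by taking norms. The model at that level is smooth. So the representative differs from the prescribed closure by a divisor from $\operatorname{Spec}\mathcal O_{F_K}$, which is zero for almost all p. Subtract these divisors to define $\mathcal Z_t$. Put $\mathcal Z_t=0$ for other t ≠ 0.

Let $\widehat{\mathcal Z}_t(y)$ be the resulting coefficient of $\widehat\Theta$. By Lemma 3, the number
$$\langle\widehat{\mathcal Z}_t(y)\rangle_X+E_t'(y,0)+h(X)E_t(y,0)$$
is independent of y, and it vanishes unless $t\in F_+$. By Proposition 4, it lies in $\mathcal R_p$ for every good p. It is therefore a rational combination of logarithms of the remaining primes. Add rational multiples of the fibres over those primes to $\mathcal Z_t$ to make it zero. This proves the degree formula.

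It remains to prove modularity. By finiteness of the class number and Dirichlet's unit theorem, every base class is equivalent in $\widehat{\mathrm{Pic}}_{\mathbb C}$ to a constant Green function. Let $\mathsf G$ be the continuous operator that inverts $dd^c$ on exact (1,1)-forms, with values of mean zero on every component. Then
$$\widehat\Theta(\tau)=\mathbf sZ(\tau)+\Big(0,\ \mathsf G\big(\Theta(\tau)-c_1(\mathbf sZ(\tau))\big)+c(\tau)\Big)$$
for a scalar series $c(\tau)$. The terms involving Z and Θ are modular by (F3). Pairing with $\bar L^n$ gives
$$\tfrac d2\,c(\tau)=-E'(\tau,0)-h(X)E(\tau,0)-\langle\mathbf sZ(\tau)\rangle_X,$$
which is also modular. ∎

## References

- [BBK] J. Bruinier, J. Burgos Gil, U. Kühn, *Borcherds products and arithmetic intersection theory on Hilbert modular surfaces*, Duke Math. J. 139 (2007).
- [Bl] D. Blasius, *Hilbert modular forms and the Ramanujan conjecture*, in Noncommutative Geometry and Number Theory, Vieweg, 2006.
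- [Br] J. Bruinier, *Regularized theta lifts for orthogonal groups over totally real fields*, arXiv:0908.3076.
- [BY] J. Bruinier, T. Yang, *CM values of automorphic Green functions on orthogonal groups over totally real fields*, arXiv:1004.3720.
- [Ca] H. Carayol, *Sur la mauvaise réduction des courbes de Shimura*, Compositio Math. 59 (1986).
- [DY] P. Daniels, A. Youcis, *Canonical integral models of Shimura varieties of abelian type*, arXiv:2402.05727.
- [Ed] B. Edixhoven, *Néron models and tame ramification*, Compositio Math. 81 (1992).
- [G2], [G3] Z. Guo, *Modular heights of unitary Shimura varieties II, III*, arXiv:2606.18579, arXiv:2606.19158.
- [GS] L. Garcia, S. Sankaran, *Green forms and the arithmetic Siegel–Weil formula*, Invent. Math. 215 (2019).
- [HM] B. Howard, K. Madapusi Pera, *Arithmetic of Borcherds products*, Astérisque 421 (2020).
- [Hö] F. Hörmann, *The geometric and arithmetic volume of Shimura varieties of orthogonal type*, arXiv:1105.5357.
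- [K1] S. Kudla, *Algebraic cycles on Shimura varieties of orthogonal type*, Duke Math. J. 86 (1997).
- [K2] S. Kudla, *Central derivatives of Eisenstein series and height pairings*, Ann. of Math. 146 (1997).
- [K3] S. Kudla, *Special cycles and derivatives of Eisenstein series*, MSRI Publ. 49 (2004).
- [Ki] M. Kisin, *Integral models for Shimura varieties of abelian type*, J. Amer. Math. Soc. 23 (2010).
- [KM] S. Kudla, J. Millson, *Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables*, Publ. Math. IHÉS 71 (1990).
- [KMP] W. Kim, K. Madapusi Pera, *2-adic integral canonical models*, Forum Math. Sigma 4 (2016).
- [KPZ] M. Kisin, G. Pappas, R. Zhou, *Integral models of Shimura varieties with parahoric level structure, II*, arXiv:2409.03689.
- [KRY] S. Kudla, M. Rapoport, T. Yang, *Modular Forms and Special Cycles on Shimura Curves*, Princeton, 2006.
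- [Li] X. Li, *On the arithmetic Siegel–Weil formula for orthogonal Shimura varieties over a general totally real field*, arXiv:2610.31173.
- [Lo] T. Lovering, *Integral canonical models for automorphic vector bundles of abelian type*, arXiv:1605.02717.
- [Mi] J. Milne, *Canonical models of (mixed) Shimura varieties and automorphic vector bundles*, in Automorphic Forms, Shimura Varieties, and L-functions I, 1990.
- [MR] V. Maillot, D. Rössler, *Conjectures sur les dérivées logarithmiques des fonctions L d'Artin aux entiers négatifs*, Math. Res. Lett. 9 (2002).
- [MZ] A. Mihatsch, W. Zhang, *On the arithmetic fundamental lemma conjecture over a general p-adic field*, J. Eur. Math. Soc. 26 (2024).
- [Q] C. Qiu, *Modularity of arithmetic special divisors for unitary Shimura varieties*, arXiv:2204.13457.
- [Sh] G. Shimura, *Arithmeticity in the Theory of Automorphic Forms*, AMS, 2000.
- [Wu] P. Wu, *Arithmetic compactifications of integral models of Shimura varieties of abelian type*, arXiv:2505.09135.
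- [Y] X. Yuan, *Modular heights of quaternionic Shimura curves*, arXiv:2205.13995.
- [YZ] X. Yuan, S. Zhang, *On the averaged Colmez conjecture*, Ann. of Math. 187 (2018).
- [YZZ1] X. Yuan, S. Zhang, W. Zhang, *The Gross–Kohnen–Zagier theorem over totally real fields*, Compositio Math. 145 (2009).
- [YZZ2] X. Yuan, S. Zhang, W. Zhang, *The Gross–Zagier Formula on Shimura Curves*, Princeton, 2013.
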